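\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newcommand{\C}{\mathbb{C}}
\newcommand{\eps}{\varepsilon}
\newcommand{\M}{\mathcal{M}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\R}{\mathcal{R}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\Z}{\mathcal{Z}}
\newcommand{\Mat}{\mathbb{M}}
\newcommand{\ovt}{\mathbin{\overline{\otimes}}}
\newcommand{\worb}{\overline{\mathcal{U}(x)}^{\sigma-w}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title{Norm density of divisible operators in factors}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 47C15; Secondary 46L10, 46L36, 47A65}
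\keywords{divisible operator, McDuff factor, full factor, approximate equivalence, unitary orbit}

\begin{abstract}
An element of a von Neumann algebra is $n$-divisible if its relative commutant has a unital type $\mathrm{I}_n$ subfactor. For every factor with separable predual and every $2\le n\le\aleph_0$, we determine whether these operators are norm dense. For finite $n$ they are dense exactly when the factor is McDuff. For $n=\aleph_0$ they are dense exactly when some central net of unitaries is not centralizing.

The first step is a theorem of Weyl--von Neumann type: in a finite von Neumann algebra, the $\sigma$-strong and norm closures of a unitary orbit coincide. The same turns out to hold for the set of $n$-divisible operators. One consequence is that the hyperfinite $\mathrm{II}_1$ factor is separably $\Z$-stable.

Finally, we show that all $\sigma$-weakly closed unitary orbits in a factor $\M\neq\C$ with separable predual are convex if and only if $\M$ is not full.
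\end{abstract}

\maketitle

\section{Introduction}

An operator $x$ in a von Neumann algebra $\M$ is called \emph{$n$-divisible} if $W^*(x)'\cap\M$ contains a unital copy of $\Mat_n$, the factor of type $\mathrm{I}_n$. Informally, $x$ is a direct sum of $n$ copies of one operator. Sherman \cite{S} introduced this notion and asked when such operators are dense.

His answers for the operator topologies are nearly complete. In particular, for finite $n$, the $n$-divisible operators are $\sigma$-strongly dense in a singly generated $\mathrm{II}_1$ factor exactly when it is \emph{McDuff}, that is, isomorphic to its tensor product with the hyperfinite $\mathrm{II}_1$ factor $\R$ \cite[Theorem 2.8]{S}. Shen and Shi \cite[Section 3]{SS} later replaced single generation by separability of the predual. For the norm topology, Sherman showed that density fails in type I, and that for $n=\aleph_0$ it fails in all semifinite algebras. He left the remaining cases open, and singled out $\R$ and the type III factors. We settle these cases for factors with separable predual.

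\begin{definition}
A net of unitaries $(u_\alpha)$ in $\M$ is \textbf{central} if $[u_\alpha,a]\to0$ $\sigma$-strongly for all $a\in\M$. It is \textbf{centralizing} if $\|u_\alpha\psi u_\alpha^*-\psi\|\to0$ for all $\psi\in\M_*$. We say that $\M$ has \textbf{property (E)} if it has a central net of unitaries which is not centralizing.
\end{definition}

\begin{theorem}\label{T:main}
Let $\M$ be a factor with separable predual.
\begin{enumerate}
\item For $2\le n<\aleph_0$, the $n$-divisible operators are norm dense in $\M$ if and only if $\M$ is McDuff.
\item The $\aleph_0$-divisible operators are norm dense in $\M$ if and only if $\M$ has property (E).
\end{enumerate}
\end{theorem}

Factors with (E) are McDuff and of type III. All injective type III factors have (E), but some McDuff type III factors do not (Remark \ref{T:examples}). Table 1 summarizes the situation.

\begin{table}[b]
\begin{center}
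\begin{tabular}{|c|c|c|c|}
\hline
Type & dense, $n<\aleph_0$ & dense, $n=\aleph_0$ & all $\worb$ convex\\ \hline
I & no & no & no\\ \hline
$\mathrm{II}_1$, $\mathrm{II}_\infty$ & iff McDuff & no & iff not full\\ \hline
III & iff McDuff & iff (E) & iff not full\\ \hline
\end{tabular}
\caption{Norm density of the $n$-divisible operators, and convexity of closed orbits, in factors $\M\ne\C$ with separable predual.}
\end{center}
\end{table}

In finite algebras more is true: a single operator is a norm limit of $n$-divisible operators as soon as it is a $\sigma$-strong limit of them (Theorem \ref{T:finite}). This rests on the fact that $\sigma$-strong and norm closures of unitary orbits agree in every finite von Neumann algebra (Corollary \ref{T:orbits}). That fact plays the role which Voiculescu's theorem \cite{V} plays in \cite{S}.

\smallskip

Sherman's interest in divisibility came from the unitary orbit $\U(x)$. He proved that $\worb$ is convex when $x$ is a norm limit of $\aleph_0$-divisible operators \cite[Theorem 4.2]{S}, and asked whether convexity can fail in a factor not of type I. It can, and we identify the factors in which it does. Recall that a factor is \emph{full} if its bounded centralizing nets are asymptotically scalar; for $\mathrm{II}_1$ factors this is the negation of property $\Gamma$.

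\begin{theorem}\label{T:convex}
Let $\M\ne\C$ be a factor with separable predual. Then $\worb$ is convex for every $x\in\M$ if and only if $\M$ is not full.
\end{theorem}

\smallskip

We use the following conventions. The words ``strongly'' and ``weakly'', applied to operators, refer to the $\sigma$-strong and $\sigma$-weak topologies. Two operators are \emph{approximately equivalent} if each is in the norm closure of the unitary orbit of the other. The standard form $L^2(\M)$ is written as a bimodule, with $\zeta^*=J\zeta$ \cite{H}. When a faithful normal state $\varphi$ is given, we put $\xi=\varphi^{1/2}$. A bounded net $(b_\alpha)$ then tends to $0$ strongly exactly when $b_\alpha\xi\to0$, and the centralizer is $\M_\varphi=\{t: t\xi=\xi t\}$. We write $\M^\omega$ for the tracial or Ocneanu ultrapower and $\M_\omega$ for the algebra of centralizing sequences. By Connes \cite[Theorem 2.2.1]{C1}, a factor with separable predual is McDuff if and only if $\M_\omega$ is noncommutative.

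\smallskip

Here is how these results relate to earlier work.

Divisible operators are \emph{reducible}, meaning that they commute with a nontrivial projection. Reducible operators are nowhere norm dense in $\mathrm{II}_1$ factors without $\Gamma$ \cite{SS}, and they are norm dense in properly infinite factors with separable predual \cite{HMS}. Hadwin, Ma and Shen conjectured that they are nowhere dense in every finite factor with separable predual \cite[Conjecture 1.1]{HMS}. Theorem \ref{T:main} disproves this. For $\R$, density had been proved within a certain $C^*$-subalgebra \cite[Section 3.2]{FJMS}. We do not decide the density of the reducible operators in factors which have $\Gamma$ but are not McDuff.

Norm approximate equivalence in $\mathrm{II}_1$ factors was studied by Ding and Hadwin \cite{DH}. The closest result to Corollary \ref{T:orbits} is due to Hua and White \cite[Corollary 5.3]{HW}, who use $KK$-theory to treat faithful nuclear embeddings of separable exact $C^*$-algebras satisfying the UCT. We need none of these hypotheses. The separable $\Z$-stability of $\R$ (Corollary \ref{T:Z}) was an open problem; see \cite[Problem XCIV]{STW} and the introduction of \cite{HW}. Farah and Szab\'o \cite{FS} proved an analogous statement for multiplier algebras of $\Z$-stable $C^*$-algebras.

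Several techniques are borrowed. Section \ref{S:finite} combines quasicentral cutoffs \cite{A} with an Elliott-type intertwining, and the tracial case of Lemma \ref{T:lift} is essentially the central surjectivity theorem of Kirchberg and R\o rdam \cite{KR}. The integration trick and the exhaustion argument in Section \ref{S:infinite} come from Connes and St\o rmer \cite{CS}, and the passage through small nilpotents follows Marrakchi's local characterization of McDuff $\mathrm{II}_1$ factors \cite{M1}. Approximate eigenvectors of the modular operator are used for related purposes in \cite{M2}. The distinction behind (E) is Haagerup's distinction between the $p$- and $u$-topologies on automorphisms \cite{H}.

\section{Closures in finite and McDuff algebras}\label{S:finite}

In this section we convert strong approximation into norm approximation. We begin with a supply of cutoffs.

\begin{lemma}\label{T:cut}
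Let $F\subset\M$ be finite and $\eps>0$. There is a map $c\mapsto k(c)$ from the positive contractions of $\M$ to themselves such that
\begin{enumerate}
\item $\|[k(c),a]\|\le\eps$ for $a\in F$, and $\|k(c)\,c\,k(c)\|\le\eps^2$;
\item $k(c)\to1$ strongly as $c\to0$ strongly;
\item $k$ is a uniform limit of noncommutative polynomials in $c$ with coefficients in $\M$.
\end{enumerate}
\end{lemma}

\begin{proof}
After decreasing $\eps$, we may assume that $F=F^*$ consists of $d$ unitaries. For $0<s<1$ put
$$\Phi(c)=\frac1d\sum_{a\in F}aca^*,\qquad z=\sum_{j\ge0}2^{-j-1}\Phi^j(c),\qquad k(c)=1-z^s.$$
Properties (2) and (3) are clear. We have $0\le z\le1$, $c\le2z$, and $aza^*\le d\,\Phi(z)\le2dz$ for $a\in F$. Operator monotonicity gives $az^sa^*\le(2d)^sz^s$, and likewise for $a^*$. Hence $\|az^sa^*-z^s\|\le(2d)^s-1$. Also
$$k(c)\,c\,k(c)\le2z(1-z^s)^2\le2s^2\sup_{0<t\le1}t\log^2t\le2s^2.$$
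So (1) holds for small $s$.
\end{proof}

Fix a faithful normal state $\varphi$. Call a bounded set $T\subset\M$ \emph{tame} if $b_\alpha t_\alpha\to0$ strongly whenever $t_\alpha\in T$ and $(b_\alpha)$ is a bounded net tending strongly to $0$. Finite sets are tame. So are bounded subsets of $\M_\varphi$, because $bt\xi=b\xi t$ for $t\in\M_\varphi$. Sums and products of tame sets are tame, and so is any set lying arbitrarily close in norm to tame sets. If $\varphi$ is a trace then every bounded set is tame, and the notion can be ignored.

\begin{lemma}\label{T:lift}
Let $F\subset\M$ be finite and $\eps>0$. There is a tame set $T$ of unitaries with the following properties.
\begin{enumerate}
\item $\|[w',a]\|\le\eps$ for all $w'\in T$ and $a\in F$.
\item For each $\eta>0$ there is $\delta>0$ such that, if $w\in\M_\varphi$ is unitary and $\|[w,a]\xi\|<\delta$ for all $a\in F$, then $\|(w-w')\xi\|<\eta$ for some $w'\in T$.
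\end{enumerate}
\end{lemma}

\begin{proof}
Let $h$ range over the self-adjoint elements of $\M_\varphi$ of norm at most $2\pi$. Choose $C>0$ so that $c_h=C^{-1}\sum_{a\in F}|[h,a]|^2$ is always a contraction. Let $k_h=k(c_h)$, with $k$ given by Lemma \ref{T:cut} for $\eps'=\eps/(4\pi+C^{1/2})$, and let $T$ consist of the unitaries $\exp(ik_hhk_h)$. This set is tame by Lemma \ref{T:cut}(3). Property (1) follows from
$$\|[\exp(ik_hhk_h),a]\|\le\|[k_hhk_h,a]\|\le4\pi\eps'+\|[h,a]k_h\|\le\eps.$$

Suppose that (2) fails for some $\eta$. Then there are unitaries $w_j\in\M_\varphi$ with $[w_j,a]\xi\to0$ for $a\in F$ and with $\|(w_j-w')\xi\|\ge\eta$ for all $w'\in T$. Partition the circle into $N$ arcs, where $2N^{-1/2}<\eta$. After passing to a subsequence, one arc $I$ satisfies $\varphi(\chi_I(w_j))\le1/N$ for all $j$. Choose a continuous function $g$ from the circle to $[-2\pi,2\pi]$ with $e^{ig(z)}=z$ off $I$, and set $h_j=g(w_j)$. Then $\|(w_j-e^{ih_j})\xi\|\le2N^{-1/2}$.

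Since $w_j$ commutes with $\xi$, we have $\|[w_j^m,a]\xi\|\le|m|\,\|[w_j,a]\xi\|$ for all integers $m$. Approximating $g$ by trigonometric polynomials gives $[h_j,a]\xi\to0$. Hence $k_j=k_{h_j}\to1$ strongly. Duhamel's formula and the identity $e^{ish_j}\xi=\xi e^{ish_j}$ now yield
$$\|(e^{ik_jh_jk_j}-e^{ih_j})\xi\|\le\|(k_jh_jk_j-h_j)\xi\|\le4\pi\|(k_j-1)\xi\|\to0,$$
a contradiction.
\end{proof}

\begin{theorem}\label{T:wvn}
Let $\varphi$ be a faithful normal state on $\M$. Suppose that $u_m\in\M_\varphi$ are unitaries and $u_m^*x_iu_m\to y_i$ strongly, for $1\le i\le d$. Then for each $\eps>0$ there is a unitary $V\in\M$ with $\|V^*x_iV-y_i\|\le\eps$ for all $i$.
\end{theorem}

\begin{proof}
Let $T_m$ be given by Lemma \ref{T:lift} for $\{x_1,\dots,x_d\}$ and $2^{-m}\eps$, and let $T_0=\{1\}$. By tameness there is $0<\eta_m\le2^{-m}$ such that
$$\|b\|\le2,\ \|b\xi\|<\eta_m\quad\Rightarrow\quad\|bt\xi\|\le2^{-m}\text{ for all }t\in T_{m-1}\cdots T_0.$$
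Let $\delta_m$ correspond to $T_m$ and $\eta_m$ as in Lemma \ref{T:lift}(2).

We have $\|[u_lu_m^*,x_i]\xi\|=\|(u_m^*x_iu_m-u_l^*x_iu_l)\xi\|$. After passing to a subsequence, we may therefore assume that $w_m=u_{m+1}u_m^*$ satisfies $\|[w_m,x_i]\xi\|<\delta_m$ for all $i$. Choose $w_m'\in T_m$ with $\|(w_m-w_m')\xi\|<\eta_m$, and put
$$t_m=w_{m-1}'\cdots w_1',\qquad V_m=t_m^*u_m.$$
Then $V_{m+1}=t_m^*w_m'^*w_mu_m$, so that
\begin{align*}
\|(V_{m+1}-V_m)\xi\|&=\|(w_m-w_m')\xi u_m\|\le2^{-m},\\
\|(V_{m+1}^*-V_m^*)\xi\|&=\|(w_m'-w_m)t_m\xi\|\le2^{-m}.
\end{align*}
Thus $V_m$ converges $\sigma$-strong* to a unitary $V$. Finally,
$$\|V_m^*x_iV_m-u_m^*x_iu_m\|=\|[t_m,x_i]\|\le\eps,$$
and norm balls are strongly closed.
\end{proof}

\begin{corollary}\label{T:orbits}
In a finite von Neumann algebra, the joint unitary orbit of any finite tuple has the same closure in the $\sigma$-strong and norm topologies.
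\end{corollary}

\begin{proof}
The algebra is a direct product of algebras with faithful normal tracial states. Apply Theorem \ref{T:wvn} in each of them, with the same $\eps$.
\end{proof}

\begin{corollary}
Let $\rho_1,\rho_2$ be unital *-homomorphisms from a $C^*$-algebra $A$ to a $\mathrm{II}_1$ factor $(\M,\tau)$, with $\tau\circ\rho_1=\tau\circ\rho_2$. If $\rho_1(A)''$ is injective, in particular if $A$ is nuclear or $\M=\R$, then $\rho_2$ is a point-norm limit of unitary conjugates of $\rho_1$.
\end{corollary}

\begin{proof}
There is a trace-preserving isomorphism $\theta:\rho_1(A)''\to\rho_2(A)''$ with $\theta\circ\rho_1=\rho_2$. By \cite{C2}, each finite subset of $\rho_1(A)$ is approximately contained, in 2-norm, in a finite-dimensional subalgebra of $\rho_1(A)''$. On such a subalgebra $\theta$ is implemented by a unitary of $\M$. Now use Corollary \ref{T:orbits}.
\end{proof}

\begin{theorem}\label{T:finite}
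Let $\M$ be a finite von Neumann algebra, $2\le n<\aleph_0$, and $x\in\M$. The following are equivalent:
\begin{enumerate}
\item $x$ is a $\sigma$-strong limit of $n$-divisible operators;
\item $x$ is a norm limit of $n$-divisible operators;
\item $x$ is approximately equivalent to an $n$-divisible operator.
\end{enumerate}
\end{theorem}

\begin{proof}
Only (1) $\Rightarrow$ (3) needs proof, and we may assume that $\M$ has a faithful normal tracial state. All systems of matrix units below are unital and of size $n$. If a system $(e_{ij})$ commutes with $x'$, then $\|[e_{ij},x]\|_2\le2\|x-x'\|_2$. So (1) provides systems that commute with $x$ arbitrarily well in 2-norm.

We claim that for every $\eta>0$ there is $\delta>0$ such that, if two systems satisfy $\|[e_{ij},x]\|_2<\delta$ and $\|[f_{ij},x]\|_2<\delta$, then some unitary $w$ satisfies
$$\|[w,x]\|_2<\eta,\qquad\|we_{ij}w^*-f_{ij}\|_2<\eta.$$
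A sequence of counterexamples would give two systems in the finite von Neumann algebra $W^*(x)'\cap\M^\omega$. They are unitarily conjugate there, since $e_{11}$ and $f_{11}$ both have center-valued trace $1/n$. Lifting the conjugating unitary gives a contradiction.

We can therefore choose systems $(e^m_{ij})$ and unitaries $w_m$ such that $\|[e^m_{ij},x]\|_2$, $\|[w_m,x]\|_2$ and $\|w_me^m_{ij}w_m^*-e^{m+1}_{ij}\|_2$ are all less than $2^{-m}$. Put $u_m=w_{m-1}\cdots w_1$. The bounded sequences $u_m^*xu_m$ and $u_m^*e^m_{ij}u_m$ are Cauchy in 2-norm. Their limits are an operator $y$ and a system of matrix units commuting with $y$. By Theorem \ref{T:wvn}, $x$ is approximately equivalent to $y$.
\end{proof}

The next result applies to all types.

\begin{theorem}\label{T:mcduff}
Let $\M$ be $\sigma$-finite, with $\M\cong\M\ovt\R$. There is a normal endomorphism $\theta$ of $\M$ which is a point-norm limit of inner automorphisms and whose range commutes with a unital copy of $\R$. Hence every $x\in\M$ is approximately equivalent to an operator which is $n$-divisible for all finite $n$.
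\end{theorem}

\begin{proof}
Write $\M=\M_0\ovt\R$ and $\R=\bigotimes_{j\ge1}\Mat_2$. Let $\varphi=\psi\otimes\tau$, where $\psi$ is a faithful normal state on $\M_0$. Let $\theta$ fix $\M_0$ and move the $j$th copy of $\Mat_2$ to position $2j$. The odd positions give a copy of $\R$ commuting with $\theta(\M)$.

Choose unitaries $u_m\in1\otimes\R\subset\M_\varphi$ with $u_m^*xu_m=\theta(x)$ for $x\in\M_0\otimes\Mat_2^{\otimes m}$. All these maps preserve the norm $\|x\xi\|$, so $u_m^*xu_m\to\theta(x)$ strongly for every $x\in\M$. Apply Theorem \ref{T:wvn}.
\end{proof}

A $C^*$-algebra is \emph{separably $\Z$-stable} if each separable subalgebra lies in a separable subalgebra $B\cong B\otimes\Z$, where $\Z$ is the Jiang--Su algebra.

\begin{corollary}\label{T:Z}
A $\mathrm{II}_1$ factor $\M$ with separable predual is separably $\Z$-stable if and only if it is McDuff.
\end{corollary}

\begin{proof}
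Let $\M$ be McDuff and $B_0\subset\M$ a separable $C^*$-subalgebra. By Theorem \ref{T:mcduff} there are separable unital $C^*$-algebras $B_0\subset B_1\subset\cdots\subset\M$ such that $B_{j+1}$ contains a sequence of unital copies of $\Z$ commuting asymptotically in norm with $B_j$. The closure of $\bigcup B_j$ has a central sequence of unital copies of $\Z$, so it is $\Z$-stable \cite[Theorem 2.2]{TW}.

Conversely, separable $\Z$-stability gives a unital embedding of $\Z$ into $W^*(x)'\cap\M^\omega$ for each $x\in\M$. The weak closure of its range is a copy of $\R$. So the 2-divisible operators are strongly dense \cite[Proposition 2.5]{S}, and $\M$ is McDuff by \cite[Section 3]{SS}.
\end{proof}

\section{Closures in infinite factors}\label{S:infinite}

Throughout this section $\M$ is a factor with separable predual. We show that (E) implies both the density of the $\aleph_0$-divisible operators and the McDuff property. Theorem \ref{T:main} will then follow quickly.

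\begin{lemma}\label{T:escape}
If $\M$ has (E), then it is of type III, and it has a central net of unitaries with $u_\alpha\zeta u_\alpha^*\to0$ weakly for every $\zeta\in L^2(\M)$.
\end{lemma}

\begin{proof}
Along a central net, any weak limit of the unitaries $\zeta\mapsto u_\alpha\zeta u_\alpha^*$ commutes with the left action of $\M$ and with $J$. It is thus a scalar, namely $\lim\langle u_\alpha\xi u_\alpha^*,\xi\rangle\in[0,1]$. Let $K$ be the closed set of all scalars obtained in this way. A central net is centralizing exactly when these unitaries tend to $1$, so (E) says that $K\ne\{1\}$.

Suppose that $(u_\alpha)$ and $(u'_\beta)$ are central nets with limits $\kappa$ and $\kappa'$. Since $u_\beta'^*bu'_\beta\to b$ for all $b\in\M$, we have
$$\limsup_\beta\|[u_\alpha u'_\beta,a]\xi\|\le\|[u_\alpha,a]\xi\|.$$
Taking first $\beta$ and then $\alpha$ to the limit shows that $\kappa\kappa'\in K$. Hence (E) implies $0\in K$.

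If $\M$ is semifinite, let $\zeta\in\M$ be a nonzero projection of finite trace. Then $\tau(\zeta u_\alpha^*\zeta u_\alpha)\to\tau(\zeta)$ along any central net, so $K=\{1\}$.
\end{proof}

\begin{proposition}\label{T:aleph}
If $\M$ has (E), the $\aleph_0$-divisible operators are norm dense.
\end{proposition}

\begin{proof}
Fix $x\in\M$ and $\eps>0$. Put $F=\{x,x^*\}$, and write $\tilde a=a\oplus a$. We first construct an isometric row $V=(s,t)$ over $\M$ such that
\begin{equation}\label{E:double}
\|aV-V\tilde a\|\le\eps,\qquad a\in F.
\end{equation}

Take $(u_\alpha)$ from Lemma \ref{T:escape}. By the Powers--St\o rmer inequality, $\|u_\alpha\varphi u_\alpha^*-\varphi\|\to2$. So there are projections $r_\alpha$ with $\varphi(r_\alpha)\to0$ and $\varphi(u_\alpha^*r_\alpha u_\alpha)\to1$. For $z_\alpha=r_\alpha u_\alpha$, the nets $z_\alpha-u_\alpha$, $z_\alpha^*$, $z_\alpha^*z_\alpha-1$ and $[z_\alpha,b]$ ($b\in\M$) all tend strongly to $0$. Using $\|b^*z_\alpha\xi\|\le\|b^*\xi\|+\|[b^*,z_\alpha]\xi\|$, we can recursively select terms $z_m$ with
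$$\|z_m^*\xi\|,\ \|(z_m^*z_m-1)\xi\|,\ \|[z_m,a]\xi\|<2^{-m}\quad(a\in F),$$
$$\|z_l^*z_m\xi\|<2^{-l}\quad(l\ne m).$$
The rows $v_m=(z_{2m},z_{2m+1})$ then satisfy $v_m^*v_m\to1$ and $av_m-v_m\tilde a\to0$ strongly. Also $v_l^*v_m\to0$ strongly as $l,m\to\infty$ with $l\ne m$.

Fix $\eps'>0$ and $l\neq m$. Apply Lemma \ref{T:cut} in $\Mat_2(\M)$, with the set $\{\tilde a:a\in F\}$, to a fixed small multiple of
$$\sum_{a\in F}\big(|av_l-v_l\tilde a|^2+|av_m-v_m\tilde a|^2\big).$$
This gives a cutoff $k$, tending strongly to $1$ as $l,m\to\infty$, such that $v_lk$ and $v_mk$ intertwine $\tilde a$ with $a$ up to $O(\eps')$ in norm. Thus
$$h=v_lk^2v_m^*+v_mk^2v_l^*$$
commutes with $F$ up to $O(\eps')$, uniformly in $l,m$. Let $\Xi=\xi\oplus\xi\in L^2(\Mat_2(\M))$. As $l,m\to\infty$, both $(hv_m-v_l)\Xi$ and $(hv_l-v_m)\Xi$ tend to $0$. So $(v_m\pm v_l)\Xi$ are approximate eigenvectors of $h$ for $\pm1$, and the unitary $w=-i\exp(i\pi h/2)$ satisfies $(wv_m-v_l)\Xi\to0$.

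After passing to a subsequence of $(v_m)$, we therefore have unitaries $w_m$ with
$$\|[w_m,a]\|\le2^{-m-1}\eps\quad(a\in F),\qquad\|(w_mv_{m+1}-v_m)\Xi\|\le2^{-m}.$$
The rows $w_1\cdots w_{m-1}v_m$ converge strongly to a row $V$ with $V^*V=\lim v_m^*v_m=1$. Since $\|v_m\|\le\sqrt2$ and $av_m-v_m\tilde a\to0$ strongly, $V$ satisfies \eqref{E:double}.

Now choose such rows $(s_j,t_j)$ with errors $2^{-j}\eps$, and form the infinite isometric row $S=(s_1,t_1s_2,t_1t_2s_3,\dots)$. By induction on its length, the finite row $(s_1,t_1s_2,\dots,t_1\cdots t_{N-1}s_N,t_1\cdots t_N)$ has error at most $\sum_{j\le N}2^{-j}\eps$. Hence $\|aS-Sa^{(\infty)}\|\le\eps$ for $a\in F$, where $a^{(\infty)}=a\oplus a\oplus\cdots$.

With $q=1-SS^*$, it follows that $x$ is within $2\eps$ of $Sx^{(\infty)}S^*+qxq$. This operator is unitarily equivalent to
$$x^{(\infty)}\oplus qxq\cong x^{(\infty)}\oplus\big(x^{(\infty)}\oplus qxq\big),$$
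which in turn is within $2\eps$ of an operator equivalent to $x^{(\infty)}\oplus x\cong x^{(\infty)}$. All the equivalences are implemented by matrices over $\M$. So $x$ is within $4\eps$ of $Ux^{(\infty)}U^*$ for a unitary row $U$, and this operator is $\aleph_0$-divisible.
\end{proof}

We turn to the McDuff property. The following estimates are standard; compare \cite{CS}. Matrices of vectors carry the norm $(\sum\|\zeta_{ij}\|^2)^{1/2}$. For a rectangular matrix $w=u|w|$ over $\M$ and a function $g$ with $g(0)=0$, write $g[w]=u\,g(|w|)$.

\begin{lemma}\label{T:lip}
Let $\zeta,\zeta'$ be self-adjoint matrices of vectors, and put $D(w)=\|w\zeta-\zeta'w\|$. Let $g:[0,\infty)\to\mathbb R$ be $1$-Lipschitz with $g(0)=0$. Then
\begin{enumerate}
\item $D(g[w])\le D(w)$;
\item $\|[g(|w^*|),\zeta']\|\le\sqrt2\,D(w)$;
\item the partial isometries $v_s=\chi_{(\sqrt s,\infty)}[w]$ satisfy
$$\int_0^\infty D(v_s)^2\,ds\le3D(w)\big(\|w\zeta\|+\|\zeta'w\|\big).$$
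\end{enumerate}
\end{lemma}

\begin{proof}
Let $h=\left(\begin{smallmatrix}0&w\\w^*&0\end{smallmatrix}\right)$ and $\tilde\zeta=\zeta'\oplus\zeta$, so that $\|[h,\tilde\zeta]\|^2=2D(w)^2$. Left and right multiplication by $h$ commute. Their joint spectral measure $\nu$ at $\tilde\zeta$ satisfies
$$\|[f(h),\tilde\zeta]\|^2=\int|f(t)-f(t')|^2\,d\nu(t,t')$$
for bounded Borel $f$. The odd and even extensions of $g$ give (1) and (2). For (3), note that $f_s(t)=\operatorname{sgn}(t)\chi_{(s,\infty)}(t^2)$ satisfies
$$\int_0^\infty|f_s(t)-f_s(t')|^2\,ds\le2|t-t'|(|t|+|t'|),$$
and apply the Cauchy--Schwarz inequality.
\end{proof}

The next lemma is the main step. A central net which is not centralizing gives approximate eigenvectors $w\xi$ of the modular operator. If $w_i$ and $w_j$ belong to the same eigenvalue, then $w_iw_j^*$ is approximately centralizing. The difficulty is that the eigenvalues may escape to infinity along the net, so we have to find many such elements at a single stage.

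\begin{lemma}\label{T:local}
Suppose that $\M$ has (E). Given self-adjoint $\zeta_1,\dots,\zeta_d\in L^2(\M)$ and $\eta>0$, there is a nonzero partial isometry $v$ with $v^2=0$ and
$$\sum_l\|[v,\zeta_l]\|^2\le\eta\sum_l\|\zeta_lv\|^2.$$
\end{lemma}

\begin{proof}
Let $\varphi=\sum_l\langle\,\cdot\,\zeta_l,\zeta_l\rangle$. If $\varphi$ is not faithful, take $v$ in the corner complementary to its support. Otherwise we may normalize it to be a state. Then $\sum_l\|\zeta_lv\|^2=\|\xi v\|^2$, and $\zeta_l=a_l\xi=\xi a_l^*$ for some contractions $a_l$.

Put $\Sigma=\{\xi,\zeta_1,\dots,\zeta_d\}$ and fix $0<\eps<1/100$. Let $X=-\frac12\log\Delta_\varphi$ and $\gamma_t=\sigma^\varphi_{-t/2}$. Thus for $b\in\M$,
$$e^{-X}b\xi=\xi b,\qquad e^{itX}b\xi=\gamma_t(b)\xi,\qquad e^{itX}\xi b=\xi\gamma_t(b).$$

\emph{Step 1: averaging.} We construct a net of finite families $(t_i,v_i)$, with $t_i>0$, $\sum t_i=1$ and $\|v_i\|\le1$, such that
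\begin{gather}
\sum t_i\|bv_i\xi\|^2\le\|b\xi\|^2\quad(b\in\M),\label{E:a}\\
N(b):=\Big(\sum t_i\|[v_i,b]\xi\|^2\Big)^{1/2}\to0\quad(b\in\M),\label{E:b}\\
\sum t_i\|\chi_{[L,\infty)}(X)v_i\xi\|^2\to1\quad(L\in\mathbb R).\label{E:c}
\end{gather}

Take $(u_\alpha)$ from Lemma \ref{T:escape}. Centrality implies that $u_\alpha\varphi u_\alpha^*\to\varphi$ weakly in $\M_*$. By Mazur's theorem there is a net of convex combinations $\psi=\sum t_iu_i\varphi u_i^*$, with the $u_i$ taken from later and later tails, such that $\|\psi-\varphi\|\to0$. The functional $\rho=\varphi+(\psi-\varphi)_+$ dominates both $\varphi$ and $\psi$. In particular $\xi=c\rho^{1/2}$ for a contraction $c$. Set $v_i=cu_i$.

Then $\sum t_i\|bv_i\xi\|^2=\psi(|bc|^2)\le\|bc\rho^{1/2}\|^2$, which is \eqref{E:a}. Next,
$$\rho(|1-c|^2)=\|\rho^{1/2}-\xi\|^2\le\|\rho-\varphi\|\to0.$$
So $c\to1$ strongly and $\sum t_i\|(v_i-u_i)\xi\|^2\to0$. Now \eqref{E:b} follows from $[v_i,b]=c[u_i,b]+[c,b]u_i$ and $\psi(|[c,b]|^2)\to0$. Finally, \eqref{E:c} holds because $\langle e^{-X}u_\alpha\xi,u_\alpha\xi\rangle=\langle\xi,u_\alpha\xi u_\alpha^*\rangle\to0$.

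By \eqref{E:a}, the seminorms $N$ satisfy $N(b)\le2\|b\xi\|$. Consequently $N(\gamma_t(b))\to0$ uniformly for $t$ in compact sets.

\emph{Step 2: a common approximate eigenvalue.} Choose a real smooth function $f$ supported in $(-\eps,\eps)$ with $\int f^2=1$, and put $f_1(s)=e^{-s}f(s)$. Write $f(s)=\int\hat f(t)e^{its}\,dt$, and similarly for $f_1$. Let $B=\max(\|\hat f\|_1,\|\hat f_1\|_1)$, a constant depending only on $\eps$. Define
$$w_i(\lambda)=\int\hat f(t)e^{-it\lambda}\gamma_t(v_i)\,dt,\qquad m(\lambda)^2=\sum t_i\|w_i(\lambda)\xi\|^2.$$
Then $w_i(\lambda)\xi=f(X-\lambda)v_i\xi$. By \eqref{E:c}, $\int_L^\infty m(\lambda)^2\,d\lambda\to1$ for every $L$. By Plancherel's theorem, for each $a\in\M$,
$$\int\sum_it_i\|[w_i(\lambda),a]\xi\|^2\,d\lambda=2\pi\int|\hat f(t)|^2N(\gamma_{-t}(a))^2\,dt\to0.$$
For $L\ge2$ we have $\int_L^\infty\lambda^{-2}\,d\lambda\le1/2$. So there are a family in our net and a number $\lambda\ge L$ such that
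$$m(\lambda)^2\ge\lambda^{-2}+\eps^{-2}\sum_{l,i}t_i\|[w_i(\lambda),a_l]\xi\|^2.$$

Fix these, and write $w_i=w_i(\lambda)$, $m=m(\lambda)$ and $\mu=e^\lambda$. Thus $m\ge1/\log\mu$, and $\mu$ can be made as large as we please while $B$ stays fixed. Let $W$ be the column with entries $\sqrt{t_i}\,w_i$, so that $\|W\xi\|=m$. For $\zeta=a\xi\in\Sigma$ we have
$$w_i\zeta-\mu\zeta w_i=[w_i,a]\xi+a(1-e^{\lambda-X})w_i\xi,$$
and therefore
\begin{equation}\label{E:good}
\|W\zeta-\mu(\zeta\otimes1)W\|\le3\eps m\qquad(\zeta\in\Sigma).
\end{equation}
We also claim that
\begin{equation}\label{E:bounds}
\|w_i\|\le B,\qquad\|\xi w_i\|\le B/\mu,\qquad\Big\|\sum t_iw_iw_i^*\Big\|\le B^2/\mu^2.
\end{equation}
The first bound is clear, and the second follows from $\mu\,\xi w_i=f_1(X-\lambda)v_i\xi$. For the third, \eqref{E:a} implies that $\sqrt{t_i}\,v_i\xi=\xi\tilde v_i$ for a row $(\tilde v_i)$ of norm at most $1$. Hence $\mu\sqrt{t_i}\,w_i=\int\hat f_1(t)e^{-it\lambda}\gamma_t(\tilde v_i)\,dt$, and these elements form a row of norm at most $B$.

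\emph{Step 3: a nilpotent.} Let $\theta=\mu^{-1/4}$ and $g(s)=(s-\theta)_+$. Replace each $w_i$ by $g[w_i]$, keeping the value of $m$. This preserves \eqref{E:bounds}, and it preserves \eqref{E:good} by Lemma \ref{T:lip}(1). Now $\|W\xi\|\ge m-\theta$. Moreover, the left support $r_i$ of the new $w_i$ satisfies $\|r_i\xi\|\le B/(\mu\theta)$, by Chebyshev's inequality and the second bound in \eqref{E:bounds}.

Consider the matrix $Y=\mu\,g(|W^*|)$. Its entries are
$$y_{ij}=\mu\sqrt{t_it_j}\,w_iZw_j^*,\qquad\text{where }Z=g(|W|)|W|^{-2},\quad\|Z\|\le1/\theta.$$
So $y_{ij}=y_{ij}r_j$, and $\|\sum_iy_{ij}y_{ij}^*\|\le t_jB^4/\theta^2$. By Lemma \ref{T:lip} and \eqref{E:good},
\begin{gather*}
\|[Y,\zeta\otimes1]\|\le3\sqrt2\,\eps m\qquad(\zeta\in\Sigma),\\
\|(\xi\otimes1)Y\|=\mu\|(\xi\otimes1)g[W]\|\ge\|g[W]\xi\|-3\eps m\ge m-2\theta-3\eps m.
\end{gather*}

Put $b_{ij}=(1-r_j)y_{ij}$. Then $b_{ij}^2=0$, and
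$$[b_{ij},\zeta]=(1-r_j)[y_{ij},\zeta]-[r_j,\zeta]y_{ij},\qquad\xi b_{ij}=\xi y_{ij}-\xi r_jy_{ij}.$$
Let $\omega_j$ stand for either $[r_j,\zeta]$ or $\xi r_j$. Since $\|\omega_j\|\le2B/(\mu\theta)$,
$$\sum_{i,j}\|\omega_jy_{ij}\|^2\le\frac{4B^2}{\mu^2\theta^2}\cdot\frac{B^4}{\theta^2}=\frac{4B^6}{\mu}.$$
Both $\theta$ and $\mu^{-1/2}$ are negligible compared with $m\ge1/\log\mu$. So for $L$ large enough,
$$\sum_{i,j}\|[b_{ij},\zeta]\|^2\le25\eps^2m^2\quad(\zeta\in\Sigma),\qquad\sum_{i,j}\|\xi b_{ij}\|^2\ge m^2/4.$$
Hence some nonzero $b=b_{ij}$ satisfies $\|[b,\zeta]\|\le\eps_1\|\xi b\|$ for all $\zeta\in\Sigma$, where $\eps_1=10\eps\sqrt{d+1}$.

\emph{Step 4: a partial isometry.} The partial isometries $v_s=\chi_{(\sqrt s,\infty)}[b]$ have square zero, and $\int\|\xi v_s\|^2\,ds=\|\xi b\|^2$. Since $\|\zeta_lb\|\le\|\xi b\|$ and $\|b\zeta_l\|\le(1+\eps_1)\|\xi b\|$, Lemma \ref{T:lip}(3) gives
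$$\int\sum_l\|[v_s,\zeta_l]\|^2\,ds\le3d\,\eps_1(2+\eps_1)\int\|\xi v_s\|^2\,ds.$$
If $\eps$ was chosen small enough, some nonzero $v_s$ has the required property.
\end{proof}

\begin{proposition}\label{T:Emcduff}
If $\M$ has (E), then it is McDuff.
\end{proposition}

\begin{proof}
Fix self-adjoint vectors $\zeta_1,\dots,\zeta_d$ and $\eta>0$. Since $\M$ is of type III, each nonzero corner $q\M q$ is isomorphic to $\M$; its standard form is $qL^2(\M)q$. We choose partial isometries $v_\beta$ by transfinite recursion, writing
$$p_\beta=v_\beta^*v_\beta+v_\beta v_\beta^*,\qquad q_\beta=1-\sum_{\alpha<\beta}p_\alpha.$$
As long as $q_\beta\ne0$, Lemma \ref{T:local} gives a nonzero $v_\beta\in q_\beta\M q_\beta$ with $v_\beta^2=0$ such that the numbers $e_{\beta l}=\|[v_\beta,q_\beta\zeta_lq_\beta]\|$ satisfy
$$\sum_le_{\beta l}^2\le\eta\sum_l\|\zeta_lp_\beta\|^2.$$
The recursion ends with $\sum p_\beta=1$. Then $v=\sum v_\beta$ satisfies $v^2=0$ and $v^*v+vv^*=1$.

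Write $\zeta_l=\sum_\beta p_\beta\zeta_lp_\beta+\zeta_l'+\zeta_l'^*$, where $\zeta_l'=\sum_\beta p_\beta\zeta_lq_{\beta+1}$. Both sums are orthogonal, and
$$\|[v_\beta,p_\beta\zeta_lp_\beta]\|\le e_{\beta l},\qquad\|p_\beta\zeta_lq_{\beta+1}\|\le\|[p_\beta,q_\beta\zeta_lq_\beta]\|\le4e_{\beta l}.$$
Therefore
$$\sum_l\|[v,\zeta_l]\|^2\le17^2\sum_{\beta,l}e_{\beta l}^2\le17^2\,\eta\sum_l\|\zeta_l\|^2.$$
Since $L^2(\M)$ is separable, we obtain a centralizing sequence of $2\times2$ matrix units. So $\M_\omega$ is noncommutative.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:main}]
Sufficiency is given by Theorem \ref{T:mcduff} and Proposition \ref{T:aleph}. For necessity, suppose that the $n$-divisible operators are norm dense. If $\M$ is finite, then $n$ is finite, $\M$ is not of type I \cite[Theorem 2.4]{S}, and strong density forces $\M$ to be McDuff \cite[Section 3]{SS}. So assume that $\M$ is infinite.

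Every finite set $F\subset\M$ lies in a singly generated $C^*$-subalgebra. Indeed, let $A$ be generated by $F$ and two isometries with complementary ranges. It has self-adjoint generators $a_1,\dots,a_d$, and $A\cong\Mat_d(A)$. The latter algebra is generated by $h+ik$, where $h=\operatorname{diag}(1,\dots,d)$ and $k$ is tridiagonal, with diagonal entries $a_j$ and with $1$'s next to the diagonal.

Approximating such generators by $n$-divisible operators, we obtain a net of unital embeddings $\pi_\alpha:\Mat_n\to\M$ with $\|[\pi_\alpha(b),a]\|\to0$ for all $b\in\Mat_n$ and $a\in\M$. If (E) fails, then $(\pi_\alpha(b))$ is centralizing for every unitary $b$, and hence for every $b$.

When $n=\aleph_0$ this is impossible. It would give $\varphi(\pi_\alpha(s_js_j^*))\to1$ for two isometries $s_1,s_2\in\Mat_n$ with orthogonal ranges. This proves (2). When $n$ is finite, the failure of (E) gives a copy of $\Mat_n$ in $\M_\omega$, so $\M$ is McDuff. If (E) holds, $\M$ is McDuff by Proposition \ref{T:Emcduff}. This proves (1).
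\end{proof}

For the examples below and for the next section we need a theorem of Marrakchi.

\begin{theorem}[{\cite[Theorem A]{M2}}]\label{T:marr}
A $\sigma$-finite factor $\N$ is full if and only if $C^*(\N,\N')$ contains the compact operators on $L^2(\N)$.
\end{theorem}

\begin{remark}\label{T:examples}
\emph{Every injective type III factor $\M$ has (E).} The identity map of $\M$ is a point-weak limit of unital completely positive maps $\Phi$ that factor through matrix algebras. Let $s_1,s_2\in\M$ be isometries with complementary ranges. As $\M$ is a simple purely infinite $C^*$-algebra, the nuclear map $\sum_js_j\Phi(\cdot)s_j^*$ is a point-norm limit of maps $s^*(\cdot)s$ with $s$ an isometry \cite[Proposition 1.7]{KP}. Choosing one of $ss_1$ and $ss_2$ each time, we get a net of isometries $v$ with $\varphi(vv^*)\le1/2$ and $v^*av\to a$ weakly for all $a$. The latter implies $[v,a]\to0$ strongly. Isometries are strong limits of unitaries (see the proof of \cite[Lemma 4.3]{S}), so after reindexing there are unitaries $u$ with $(u-v)\xi\to0$. They form a central net with $\varphi(u^*vv^*u)\to1$, which cannot be centralizing.

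\emph{If $\N$ is a full type III factor, then $\M=\N\ovt\R$ does not have (E).} Let $\varphi=\psi\otimes\tau$. By Theorem \ref{T:marr}, the projection $P$ onto $\psi^{1/2}\otimes L^2(\R)$ lies in $C^*(\M,\M')$. So $u_\alpha\xi-Pu_\alpha\xi\to0$ along any central net. Since $\Delta_\varphi$ is the identity on the range of $P$,
$$\langle u_\alpha\xi u_\alpha^*,\xi\rangle=\langle\Delta_\varphi^{1/2}u_\alpha\xi,u_\alpha\xi\rangle\ge\|Pu_\alpha\xi\|^2\to1,$$
and Lemma \ref{T:escape} rules out (E). In this type III factor, the $n$-divisible operators are norm dense for every finite $n$ but not for $n=\aleph_0$.
\end{remark}

\section{Fullness and convexity of closed orbits}\label{S:convex}

In this section we prove Theorem \ref{T:convex}. Again all factors have separable predual. For convexity, no divisibility is needed; central projections in the ultrapower are enough.

\begin{proposition}\label{T:nonfull}
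If $\M$ is not full, then $\worb$ is convex for every $x\in\M$.
\end{proposition}

\begin{proof}
The algebra $\M_\omega$ is diffuse \cite[Theorem XIV.4.7]{T}. It therefore contains a projection $p$ whose representing sequences converge weakly to $1/2$ along $\omega$. Let $y\in\U(x)$ and let $u\in\M$ be unitary. The unitary $w=pu+(1-p)\in\M^\omega$ is represented by a sequence of unitaries $(w_k)$. Since $p$ commutes with $\M$, we have $w^*yw=pu^*yu+(1-p)y$. Thus $w_k^*yw_k\to\frac12(u^*yu+y)$ weakly along $\omega$. So $\worb$ contains the midpoint of any two elements of $\U(x)$, and being closed, it is convex.
\end{proof}

For the converse we use a weak form of spectral gap.

\begin{lemma}\label{T:gap}
Let $\N$ be an infinite-dimensional full factor. There are a faithful normal state $\varphi$ and unitaries $a_1,\dots,a_d\in\N$, with $d=2$ if $\N$ is finite, such that the following holds. If $\|b_\alpha\|\le2$ and $[b_\alpha,a_l]\to0$ strongly for each $l$, then
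$$\limsup_\alpha\|b_\alpha\xi-\varphi(b_\alpha)\xi\|\le1/10.$$
\end{lemma}

\begin{proof}
In a $\mathrm{II}_1$ factor without $\Gamma$, Shen and Shi \cite[Section 4]{SS} find two unitaries and a constant $c>0$ with $\|[b,a_1]\|_2+\|[b,a_2]\|_2\ge c\|b-\tau(b)\|_2$ for all $b$. This settles the finite case.

In general, let $P$ be the projection onto $\C\xi$. By Theorem \ref{T:marr}, $P$ is within $1/40$ of an operator $T=\sum a_la_l'$, with $a_l\in\N$ unitary and $a_l'\in\N'$. Then $[b_\alpha,T]\xi\to0$, while $[b_\alpha,P]\xi=b_\alpha\xi-\varphi(b_\alpha)\xi$.
\end{proof}

We now encode the $a_l$ in the supporting lines of the numerical range of a single operator. Unitaries that asymptotically respect these lines will be forced close to a fixed copy of $\Mat_2$, where they cannot produce a midpoint.

\begin{proof}[Proof of Theorem \ref{T:convex}]
By Proposition \ref{T:nonfull}, it remains to find a nonconvex $\worb$ when $\M\ne\C$ is full. In a matrix algebra, any nontrivial projection will do. Otherwise we can write $\M=\Mat_m(\Mat_2\otimes\N)$, where $\N$ has unitaries $a_1,\dots,a_d$ as in Lemma \ref{T:gap} and $m=d+2$. Indeed, if $\M$ is infinite we take $\N\cong\M$, and if it is finite we take for $\N$ a corner of trace $1/8$, which is again full.

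Let $H$ be the self-adjoint $m\times m$ matrix over $1\otimes\N$ with zero diagonal, whose nonzero entries above the diagonal are
$$H_{1j}=1\quad(2\le j\le m),\qquad H_{2,l+2}=a_l\quad(1\le l\le d).$$
Let $k=\operatorname{diag}(1,-1)\otimes1\in\Mat_2\otimes\N$. Choose distinct points $z_1,\dots,z_m$ in an open quarter of the unit circle. For small $\eps>0$, define
$$G=1+\eps H,\qquad(T_0)_{ij}=\frac{2z_iz_j}{z_i+z_j}\,G_{ij},\qquad T_\pm=T_0\pm\sqrt{-1}\,\eps z_1\,k\,e_{11}.$$
The operators $x_\pm=G^{-1/2}T_\pm G^{-1/2}$ are conjugate by the flip in $\Mat_2$. We show that their midpoint $x_0=G^{-1/2}T_0G^{-1/2}$ is not in the weakly closed orbit of $x=x_+$.

A direct computation gives
$$\big(G-\operatorname{Re}(\bar z_lT_0)\big)_{ij}=-\frac{\bar z_l(z_l-z_i)(z_l-z_j)}{z_i+z_j}\,G_{ij}.$$
So this matrix has zero $l$th row and column. The same is true of $L_l=G-\operatorname{Re}(\bar z_lT_+)$, since the additional term lies in the $(1,1)$ entry and vanishes when $l=1$. As $\eps\to0$, $L_l$ tends in norm to the diagonal matrix with entries $1-\operatorname{Re}(\bar z_lz_i)$. We may therefore fix $\eps$ and $c>0$ so that
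$$L_l\ge c(1-e_{ll})\quad(1\le l\le m),\qquad\|G^{1/2}\|\,\|G^{-1/2}\|\le2.$$

Suppose that $u^*xu\to x_0$ weakly along a net of unitaries, whose index we suppress. Then $w=G^{-1/2}uG^{1/2}$ satisfies
$$\|w\|\le2,\qquad w^*Gw=G,\qquad w^*T_+w\to T_0\text{ weakly}.$$
It follows that $e_{ll}w^*L_lwe_{ll}\to0$ weakly, and so $(1-e_{ll})we_{ll}\to0$ strongly. Thus the off-diagonal entries of $w$ tend strongly to $0$. Its diagonal entries $w_j\in\Mat_2\otimes\N$ consequently satisfy
$$w_j^*w_j\to1,\qquad w_i^*H_{ij}w_j\to H_{ij},\qquad w_1^*kw_1\to0\qquad\text{weakly}.$$
Whenever $H_{ij}$ is unitary, the first two relations give $|H_{ij}w_j-w_iH_{ij}|^2\to0$ weakly. The first row of $H$ then shows that $w_j-w_1\to0$ strongly, and the second row shows that $[w_1,a_l]\to0$ strongly for every $l$.

Apply Lemma \ref{T:gap} to the four entries of $w_1$. After passing to a subnet, there is $C\in\Mat_2$ such that
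$$\limsup\|w_1(e\otimes\xi)-Ce\otimes\xi\|\le1/5$$
for all unit vectors $e\in\C^2$. Since $\|w_1(e\otimes\xi)\|\to1$, the matrix $C$ is invertible. Choose $e$ so that $k$ fixes $Ce\otimes\xi$. Then $\limsup\|(1-k)w_1(e\otimes\xi)\|\le2/5$, and hence
$$\liminf\langle w_1^*kw_1(e\otimes\xi),e\otimes\xi\rangle\ge3/5.$$
This contradicts $w_1^*kw_1\to0$.
\end{proof}

\begin{remark}
By Theorem \ref{T:convex}, every $\worb$ is convex in $\R$, where there are no $\aleph_0$-divisible operators at all. The same holds in the second example of Remark \ref{T:examples}, where they exist but are not dense. On the other hand, the free group factors and all full type III factors with separable predual contain operators for which $\worb$ is not convex.
\end{remark}

\end{document}
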